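\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,geometry,enumerate}

\theoremstyle{definition}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}

\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Zl}{\overline{\mathbb{Z}}_\ell}
\newcommand{\Fl}{\overline{\mathbb{F}}_\ell}
\newcommand{\Wh}{\mathcal{W}_c}
\newcommand{\E}{\mathfrak{E}}
\newcommand{\R}{\mathfrak{R}}
\newcommand{\Z}{\mathfrak{Z}}
\newcommand{\Par}{\mathcal{P}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Lb}{\mathcal{L}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\g}{\widehat{\mathfrak{g}}}
\DeclareMathOperator{\Hom}{Hom}
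\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\St}{St}

\title{Constant terms and local Langlands in families in depth zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a non-Archimedean local field of residual characteristic $p$, let $G$ be an unramified reductive group over $F$, and let $\ell\neq p$ be a prime. The local Langlands conjecture in families of Dat, Helm, Kurinczuk and Moss predicts that the endomorphism ring of the Gelfand--Graev representation of $G$ over $\Zl$ is the ring of invariant functions on the scheme of Langlands parameters. We prove the depth zero part of this conjecture for all such $G$ and $\ell$, the isomorphism being the morphism of Fargues and Scholze. The Jacquet modules of the Gelfand--Graev representation are the Gelfand--Graev representations of the Levi subgroups, so endomorphisms have constant terms. We show that these determine the integral structure through their leading terms. We then realize every leading term by an integral function of the parameter, defined as a Lefschetz number on a flag variety of the dual group. As applications, the integral Bernstein center surjects onto the depth zero endomorphism ring, and each semisimple tame parameter modulo $\ell$ belongs to exactly one irreducible generic representation of depth zero.
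\end{abstract}

\section{Introduction}

The space $\Wh(G,\psi)$ of compactly supported Whittaker functions on a quasi-split $p$-adic group is expected to correspond to the structure sheaf of the space of Langlands parameters. One precise form of this expectation is the local Langlands conjecture in families of Dat, Helm, Kurinczuk and Moss (\cite{DHKMb}). It asserts that the integral invariant functions on the scheme of parameters act through the Bernstein center, and that this action identifies them with the endomorphisms of $\Wh(G,\psi)$. For $\mathrm{GL}_n$ this is a theorem of Helm and Moss (\cite{HM}). For symplectic, unitary and odd special orthogonal groups it is proved in \cite{DHKMb} after inverting finitely many primes. At the remaining primes Girsch and Kurinczuk constructed the transfer to $\mathrm{GL}_N$ in families and conjectured its surjectivity (\cite[Theorem 1.5, Conjecture 6.13]{GK}). For an arbitrary unramified group, Zhu's tame categorical correspondence (\cite{Zhu}) treats depth zero over $\Ql$, and the unipotent part over $\Fl$ under a lower bound on $\ell$. The analogue for finite reductive groups was studied by Bonnaf\'e--Kessar and Li, and proved at good primes by Li and Shotton (\cite{BK,Li,LS}).

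In Theorem \ref{theorem main} we prove the depth zero part of the conjecture over $\Zl$, for every unramified group and every $\ell\neq p$. To our knowledge this was open for the exceptional groups, and for most classical groups at the non-banal primes. We do not treat positive depth or ramified groups. A related principle was established by Matringe in \cite{Mat}, following Bushnell--Henniart (\cite{BH}) and Delorme: a Jacquet module of the Whittaker space of $G$ is the Whittaker space of a Levi subgroup, so that constant terms faithfully record asymptotic behaviour, and this can be used to control integrality. We define analogous constant terms for endomorphisms. In Proposition \ref{proposition leading term} we show that the depth zero endomorphism ring has a filtration indexed by dominant cocharacters, whose graded pieces are read off from the leading terms of constant terms. These pieces are Gelfand--Graev algebras of finite Levi subgroups, and in Proposition \ref{proposition inertial} we identify them with rings of functions of tame inertia. The main new construction is in Section \ref{section Lefschetz}, where we produce an integral function on the scheme of parameters with any prescribed leading term. The theorem then follows by induction. The applications to the Bernstein center, to representations modulo $\ell$ and to families are in Section \ref{section applications}.

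The morphism that we prove to be bijective is due to Fargues and Scholze (\cite{FS}). To evaluate it on tame inertia we use a recent theorem of Cotner and Feng (\cite[Theorem 1.1.1]{Cot}), which is our only input available just as a preprint. Our computation of leading terms is modelled on the Satake transform with coefficients in a $K$-type, as in \cite{Her2}, and the duality argument in Proposition \ref{proposition inertial} is taken from \cite{Li,LS}. On unramified parameters our Lefschetz numbers are the Hall--Littlewood polynomials of \cite{Mac}, whose expression through flag varieties is classical. The complex on which we take traces comes from the Grothendieck--Springer map, as in the coherent Springer theory used in \cite{Zhu}.

\section{Notations}

\subsection{Reductive groups}\label{section groups}

The field $F$ has ring of integers $O$, valuation $v$, uniformizer $\varpi$, and residue field $k$ with $q$ elements. Its characteristic is arbitrary. We fix a reductive model of $G$ over $O$, a Borel subgroup $B=TU$, and the maximal split subtorus $A\subseteq T$. Algebraic groups and their groups of $F$-points are denoted by the same letters. We put $K=G(O)$, and we write $K_1$ and $J$ for the inverse images in $K$ of the subgroups $\{1\}$ and $U(k)$ of $G(k)$. For a standard parabolic subgroup $P=MN$ we write $P^-=MN^-$ for its opposite, and $K_M=M(O)$. We say that $G$ has \emph{connected center} if its center is a torus. In that case so do its Levi subgroups, and the derived group of the dual group $\hG$ is simply connected.

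Let $W$ be the absolute Weyl group, and let $\theta$ be the action of Frobenius on $\hG$ and on $X_*(T)=X^*(\hT)$. We fix a positive definite integer valued form $(\ ,\ )$ on $X_*(T)$, invariant under $W$ and $\theta$, with norm $\|\ \|$. Let $X^+$ be the set of dominant elements of $X_*(A)=X_*(T)^\theta$. For $\mu\in X^+$ we put $\varpi^\mu=\mu(\varpi)$, and we denote by $M_\mu$ the centralizer of $\mu$, a standard Levi subgroup. The linear form $(\ \cdot\ ,\mu)$ defines a rational character of $M_\mu$, and also a cocharacter of $Z(\hM_\mu)^\theta$. We denote both by $\eta_\mu$.

If $\lambda,\mu\in X^+$ and $\nu$ lies in the convex hull of $W\lambda$, then
\begin{equation}\label{equation convexity}
(\nu,\mu)\leq(\lambda,\mu),\qquad\text{and}\qquad (\nu,\lambda)=(\lambda,\lambda)\ \text{ only if }\ \nu=\lambda .
\end{equation}
We use the standard relations between the Cartan and Iwasawa decompositions (\cite[4.4.4]{BT}, \cite{Mac}). If $U^-\varpi^\nu K$ meets $K\varpi^\lambda K$, then $\nu$ lies in the convex hull of $W\lambda$, and
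\begin{equation}\label{equation Cartan Iwasawa}
U^-\varpi^\lambda K\cap K\varpi^\lambda K=\varpi^\lambda K .
\end{equation}

\subsection{Smooth representations}

Representations are smooth, with coefficients in $\Zl$ unless otherwise stated. We fix $\sqrt q\in\Zl$, and write $i_P$ and $r_P$ for normalized parabolic induction and restriction. The center of the category of smooth $\Zl[G]$-modules is denoted by $\Z_G$. For a point $y$ of the reduced building, $G_y$ is its stabilizer and $G_{y+}$ is the pro-$p$ radical of its parahoric subgroup. Every representation is uniquely the direct sum of a \emph{depth zero} part, generated by its $G_{y+}$-invariants as $y$ varies, and a part with no such invariants (\cite[Appendix]{Dat}).

We fix a non-degenerate character $\psi:U\to\Zl^\times$ which is trivial on $U\cap K_1$ and induces a non-degenerate character of $U(k)$. We write $\psi_J$ for the inflation of the latter to $J$. We put $\Wh(G,\psi)=\ind_U^G\psi$ and
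\[
\Gamma_G=\ind_{U(k)}^{G(k)}\psi,\qquad V_G=\ind_K^G\Gamma_G=\ind_J^G\psi_J,
\]
\[
E_G=\End_{G(k)}(\Gamma_G),\qquad \E_G=\End_G(V_G).
\]
The $G$-module $V_G$ is finitely generated and projective. It is spanned by the elements $[g,w]=g\cdot w$ with $g\in G$ and $w\in\Gamma_G$. The ring $\E_G$ is the Hecke algebra of $(J,\psi_J)$. Since $J$ is pro-$p$, it is free over $\Zl$ and its formation commutes with change of coefficients. The same notations apply to standard Levi subgroups, with the restriction of $\psi$.

\subsection{Tame parameters}\label{section parameters}

We fix a topological generator of tame inertia and a lift of the arithmetic Frobenius. We normalize class field theory so that this lift corresponds to a uniformizer, which we take to be $\varpi$. The opposite normalization changes parameters by the Chevalley involution, which does not affect our statements. With ${}^LG=\hG\rtimes\langle\theta\rangle$, the scheme of tame parameters over $\mathbb{Z}_\ell$ is
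\[
\Par_G=\{(s,\varphi)\in\hG\times\hG\theta,\ \varphi s\varphi^{-1}=s^q\}.
\]
It is flat and reduced, and it is open and closed in the scheme $Z^1(W_F,\hG)$ of all parameters (\cite{DHKMa}, \cite[VIII.1]{FS}). We set
\[
\R_G=\mathcal{O}(\Par_G)^{\hG}\otimes_{\mathbb{Z}_\ell}\Zl .
\]
The points of $\R_G$ over $\Ql$ or $\Fl$ are the conjugacy classes of semisimple tame parameters (\cite[VIII.3]{FS}). Over $\Ql$, semisimplicity means that $\varphi$ is semisimple and that $s$ has finite order, necessarily prime to $p$. An element of $\R_G$ is determined by its values at these $\Ql$-points.

Restriction to $\Par_M$ gives a morphism $\res_M:\R_G\to\R_M$. We put $\Cl_G=\Zl[\hG]^{\hG}=\Zl[\hT]^W$, and we send $b\in\Cl_G$ to the element $(s,\varphi)\mapsto b(s)$ of $\R_G$, still denoted by $b$.

\section{Preliminary results}

\subsection{The depth zero summand and a theorem of Bushnell--Henniart}

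Statements like the next one are known to experts. We include a proof since we need it integrally.

\begin{prop}\label{proposition depth zero}
Give $U\cap K$ volume one. The map $I(f)(g)=\int_U\psi(u)^{-1}f(ug)\,du$ identifies $V_G=\ind_J^G\psi_J$ with the depth zero summand of $\Wh(G,\psi)$.
\end{prop}
\begin{proof}
Since $V_G$ has depth zero, it suffices to show that $I$ is bijective on $G_{y_0+}$-invariants for every point $y_0$. The apartment of $A$ is a strict fundamental domain for both $H=J$ and $H=U$. So the two spaces of invariants are direct sums indexed by the points $y$ of this apartment which are conjugate to $y_0$. After a right translation, the summand indexed by $y$ consists of the right $G_{y+}$-invariant functions supported on $HG_y$. By restriction, it is the space of finitely supported functions on $G_y/G_{y+}$ which transform on the left under $H\cap G_y$ by the given character.

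Take the origin of the apartment at the point fixed by $K$. If $\alpha(y)>0$ for a simple root $\alpha$, then $U_\alpha\cap K\subseteq G_{y+}$. Both characters are nontrivial on this subgroup, so both summands vanish. Otherwise $U\cap G_y\subseteq K$ and $J\cap B^-\subseteq G_{y+}$. From $J=(U\cap K)(J\cap B^-)$ we get
\[
JG_y=(U\cap K)G_y,\qquad J\cap G_y=(U\cap G_y)(J\cap B^-).
\]
The two summands therefore restrict to the same space of functions on $G_y$. Moreover, if $f$ is in the summand for $J$, then $I(f)$ is supported on $UG_y$ and agrees with $f$ on $G_y$.
\end{proof}

By \cite[4.3]{BH}, if a Bernstein component of $\Wh(G,\psi)\otimes\Ql$ is nonzero, its endomorphism ring is the center of the corresponding block. Hence $\E_G\otimes\Ql$ is commutative, reduced and of finite type. Let $\Pi_G$ be the set of irreducible quotients of $V_G\otimes\Ql$. For $\pi\in\Pi_G$ the space $\Hom_G(V_G,\pi)$ is a line, on which $e\in\E_G\otimes\Ql$ acts by a scalar $e(\pi)$. All points of $\E_G\otimes\Ql$ are obtained in this way, so $e$ is determined by the function $\pi\mapsto e(\pi)$.

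\subsection{The morphism of Fargues--Scholze}

The following is contained in \cite[Theorem I.9.6, IX.5--IX.7]{FS}.

\begin{thm}\label{theorem FS}
Each irreducible representation $\pi$ of $G$ over $\Ql$ or $\Fl$ has a semisimple parameter $\phi_\pi$, determined by the action of the excursion operators, which are defined over $\Zl$.
\begin{enumerate}[(i)]
\item There is a morphism from $\mathcal{O}(Z^1(W_F,\hG)_{\Ql})^{\hG}$ to the Bernstein center over $\Ql$ such that $f$ acts on $\pi$ by $f(\phi_\pi)$. If $G$ has connected center, it sends functions defined over $\Zl$ into $\Z_G$.
\item The map $\pi\mapsto\phi_\pi$ is compatible with central characters and with twisting by characters of torus quotients of $G$.
\item If $\pi$ is a subquotient of $i_P(\sigma)$ with $\sigma$ irreducible, then $\phi_\pi$ is the image of $\phi_\sigma$.
\item If $G\to\tG$ induces an isomorphism of adjoint groups and $\pi$ is a constituent of the restriction of an irreducible $\widetilde\pi$, then $\phi_\pi$ is the image of $\phi_{\widetilde\pi}$.
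\end{enumerate}
\end{thm}

We extend functions on $\Par_G$ by zero and let the Bernstein center act on $V_G\otimes\Ql$. This gives a multiplicative linear map
\[
\Psi_G:\R_G\otimes\Ql\to\E_G\otimes\Ql,\qquad \Psi_G(f)(\pi)=f(\phi_\pi).
\]
If $G$ has connected center, then $\Psi_G(\R_G)\subseteq\E_G$.

\subsection{Regular characters and a theorem of Cotner--Feng}\label{section DL}

Here $G$ has connected center. Let $G^*$ be the Deligne--Lusztig dual of $G_k$. A semisimple class $x$ of $G^*(k)$ has a connected centralizer, whose group of $k$-points we denote by $C(x)$. Lifting eigenvalues to roots of unity in $\Ql$ gives a class $\widehat x\in\hT(\Ql)/W$. The map $x\mapsto\widehat x$ is a bijection onto the set of classes of semisimple elements $s$ with $s^q$ conjugate to $\theta(s)$. We make the choices of roots of unity which correspond to our generator of tame inertia.

By \cite[Theorem 10.7]{DL}, $\Gamma_G\otimes\Ql$ is multiplicity free, with exactly one constituent $\chi_x$ in the Lusztig series of each $x$. This constituent occurs with multiplicity $\pm1$ in every Deligne--Lusztig character $R_S(\vartheta)$ of that series, and
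\begin{equation}\label{equation degree}
\chi_x(1)=|G(k)|_{p'}\,|C(x)|_p\,/\,|C(x)|_{p'} .
\end{equation}
Thus $E_G\otimes\Ql$ is the algebra of all functions of $x$.

The theorem of Cotner and Feng (\cite[Theorem 1.1.1]{Cot}) states that $\phi_\pi$ is the parameter of DeBacker--Reeder and Kaletha whenever $\pi$ is a non-singular supercuspidal $\Ql$-representation of depth zero. By the construction in \cite[Section 4]{DR}, it has the following special case, which is all we use.

\begin{thm}\label{theorem CF}
Let $S$ be an elliptic maximal torus of $G_k$, and $\vartheta$ a character of $S(k)$ in general position, with dual class $x$. Let $\pi$ be compactly induced from an extension of $\pm R_S(\vartheta)$ to $Z(G)K$. Then $\phi_\pi$ is a tame parameter $(s,\varphi)$ with $s$ in the class $\widehat x$.
\end{thm}

\section{The constant term map and its leading term}

We first prove an integral depth zero form of the isomorphism of \cite[2.2]{BH}, whose dual is the constant term map on Whittaker functions by \cite{Mat}.

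\begin{lemma}\label{lemma BH}
For $P=MN$ standard, one has $(\Gamma_G)_{N^-(k)}\simeq\Gamma_M$ and $r_{P^-}(V_G)\simeq V_M$.
\end{lemma}
\begin{proof}
Decompose $\Gamma_G$ according to the double cosets $P^-(k)wU(k)$. For a double coset other than $P^-(k)U(k)$, there is a simple root $\alpha$ with $wU_\alpha w^{-1}\subseteq N^-$. As $\psi$ is nontrivial on $U_\alpha(k)$, the corresponding summand has no $N^-(k)$-coinvariants. The remaining summand has coinvariants $\Gamma_M$.

Since $G=P^-K$, it follows that $(V_G)_{N^-}\simeq\ind_{K_M}^M\Gamma_M=V_M$. The isomorphism sends the class of $[nm,w]$ to $[m,\overline w]$, for $n\in N^-$ and $m\in M$. Finally $V_M$ is isomorphic to its twist by $\delta_{P^-}^{-1/2}$, by rescaling each $[m,\overline w]$ by a power of $\sqrt q$.
\end{proof}

By functoriality we obtain the \emph{constant term map} $c_M:\E_G\to\E_M$, a morphism of rings.

Now let $\mu\in X^+$ and $M=M_\mu$. We grade $V_M$ by giving $[m,w]$ the degree $v(\eta_\mu(m))$, and this induces a grading of $\E_M$. We grade $\R_M$ by declaring $f$ homogeneous of degree $d$ if $f(s,\eta_\mu(z)\varphi)=z^df(s,\varphi)$. In both cases we speak of the \emph{$\mu$-degree}. The central element $\varpi^\mu$ of $M$ defines a unit of $\E_M$, which we denote by the same symbol. We also view $\mu$ as a character of ${}^LM$ trivial on $\theta$, so that $\mu(\varphi)$ is an element of $\R_M$.

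\begin{lemma}\label{lemma compatibility}
One has $c_M\circ\Psi_G=\Psi_M\circ\res_M$. The map $\Psi_M$ respects the $\mu$-degree, and $\Psi_M(\mu(\varphi)f)=\varpi^\mu\Psi_M(f)$.
\end{lemma}
\begin{proof}
For $\sigma\in\Pi_M$, Lemma \ref{lemma BH} gives
\begin{equation}\label{equation Frobenius}
\Hom_G(V_G,i_{P^-}\sigma)=\Hom_M(V_M,\sigma).
\end{equation}
As $V_G$ is projective, $i_{P^-}\sigma$ has a subquotient $\pi\in\Pi_G$, and $c_M(e)(\sigma)=e(\pi)$ for all $e$. The first assertion now follows from Theorem \ref{theorem FS}(iii).

Let $\chi_z(m)=z^{v(\eta_\mu(m))}$. If $e\in\E_M$ is homogeneous of degree $d$, then $e(\sigma\chi_z)=z^de(\sigma)$. The other two assertions therefore follow from Theorem \ref{theorem FS}(ii).
\end{proof}

For $\lambda\in X^+$, let $\E_G^\lambda$ be the set of $e\in\E_G$ which map $[1,\Gamma_G]$ into the span of $[K\varpi^\lambda K,\Gamma_G]$. The Cartan decomposition gives
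\[
\E_G=\bigoplus_{\lambda\in X^+}\E_G^\lambda,\qquad \E_G^0=E_G .
\]

\begin{prop}\label{proposition leading term}
Let $\lambda,\mu\in X^+$ and $e\in\E_G^\lambda$. Then $c_{M_\mu}(e)$ has $\mu$-degree at most $(\lambda,\mu)$. For $\mu=\lambda$, its component of degree $(\lambda,\lambda)$ is $\varpi^\lambda\sym(e)$ with $\sym(e)\in E_{M_\lambda}$, and the map
\[
\sym:\E_G^\lambda\to E_{M_\lambda}
\]
is an isomorphism of $\Zl$-modules.
\end{prop}
\begin{proof}
Put $g=\varpi^\lambda$, $K'=K\cap gKg^{-1}$ and $\Gamma=\Gamma_G$. Let $M_\lambda N$ be the standard parabolic subgroup attached to $\lambda$. By Frobenius reciprocity, the elements of $\E_G^\lambda$ are given by
\begin{equation}\label{equation Hecke}
e[1,w]=\sum_{h\in K/K'}[hg,u(h^{-1}w)],
\end{equation}
where $u$ runs over the linear endomorphisms of $\Gamma$ satisfying $u(hw)=(g^{-1}hg)u(w)$ for $h\in K'$. We have $K'=(gN(O)g^{-1})\,K_{M_\lambda}\,N^-(O)$, and both $gN(O)g^{-1}$ and $g^{-1}N^-(O)g$ lie in $K_1$. So the condition on $u$ says that
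\[
u\in\Hom_{M_\lambda(k)}\big(\Gamma_{N^-(k)},\Gamma^{N(k)}\big).
\]

Consider the term of (\ref{equation Hecke}) indexed by $h$, and let $\nu$ be such that $hg\in U^-\varpi^\nu K$. Its image in $V_{M_\mu}$ is homogeneous of degree $(\nu,\mu)$. Since $\nu$ lies in the convex hull of $W\lambda$, the first assertion follows from (\ref{equation convexity}).

Now take $\mu=\lambda$. By (\ref{equation convexity}) and (\ref{equation Cartan Iwasawa}), only the term $h=1$ has degree $(\lambda,\lambda)$. Hence, up to a fixed power of $\sqrt q$, the top component of $c_{M_\lambda}(e)$ is $\varpi^\lambda$ times the composite
\[
\Gamma_{M_\lambda}=\Gamma_{N^-(k)}\xrightarrow{\ u\ }\Gamma^{N(k)}\longrightarrow\Gamma_{N^-(k)}=\Gamma_{M_\lambda}.
\]
By the theorem of Howlett and Lehrer (\cite[Theorem 2.4]{HL}), the natural map from $N(k)$-invariants to $N^-(k)$-coinvariants is bijective for any representation of $G(k)$ over a ring in which $p$ is invertible. So $\sym$ is bijective.
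\end{proof}

\section{The inertial part}

In this section $G$ has connected center. Since $\Hom_K(\Gamma_G,\pi)$ is a line, each $\pi\in\Pi_G$ contains exactly one of the $\chi_x$. We denote the corresponding class by $x(\pi)$. Then $e(\pi)=e(x(\pi))$ for $e\in E_G\otimes\Ql$.

\begin{lemma}\label{lemma inertia}
For $\pi\in\Pi_G$, the parameter $\phi_\pi$ is tame, and it is of the form $(s,\varphi)$ with $s$ in the class $\widehat{x(\pi)}$.
\end{lemma}
\begin{proof}
Embed $\pi$ in $i_{P^-}\sigma$ with $\sigma$ irreducible and supercuspidal. Then $\sigma\in\Pi_M$ by (\ref{equation Frobenius}). The $K_1$-invariants of $i_{P^-}\sigma$ are obtained by Harish-Chandra induction from the $(K_1\cap M)$-invariants of $\sigma$. By Lemma \ref{lemma BH}, $\chi_{x(\pi)}$ occurs in the representation induced from $\chi_{x(\sigma)}$. Harish-Chandra induction respects Lusztig series, so $x(\pi)$ is the image of $x(\sigma)$. By Theorem \ref{theorem FS}(iii) we may therefore assume that $\pi$ is supercuspidal.

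Then $\chi_x$ is cuspidal for $x=x(\pi)$, and $\pi$ is compactly induced from an extension of $\chi_x$ to $Z(G)K$ (\cite[Section 6]{MP}). As $\chi_x$ occurs in every $R_S(\vartheta)$ of its series, all rational maximal tori of the centralizer of $x$ are elliptic in $G^*$. This centralizer is connected and quasi-split, so it is an elliptic torus. Hence $\chi_x=\pm R_S(\vartheta)$ with $S$ elliptic and $\vartheta$ in general position, and Theorem \ref{theorem CF} applies.
\end{proof}

\begin{prop}\label{proposition inertial}
One has $\Psi_G(\Cl_G)=E_G$.
\end{prop}
\begin{proof}
By Lemma \ref{lemma inertia}, for $b\in\Cl_G$ the element $\Psi_G(b)$ is the function $x\mapsto b(\widehat x)$ of $E_G\otimes\Ql$. It also belongs to $\E_G$, of which $E_G$ is a direct summand. So $\mathsf{K}:=\Psi_G(\Cl_G)$ is contained in $E_G$. The derived group of $G^*$ is simply connected, so every irreducible representation of $G^*(k)$ in characteristic $p$ is the restriction of an algebraic one (Steinberg, see \cite[Appendix]{Her1}). Therefore $\mathsf{K}$ is the $\Zl$-span of the $p$-modular Brauer characters of $G^*(k)$.

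For $e\in E_G\otimes\Ql$ let $\tau(e)$ be the trace of $e$ on $\Gamma_G\otimes\Ql$, divided by the rank $|G(k)|_{p'}$ of $\Gamma_G$. In a basis of $\Gamma_G$ indexed by the cosets of $U(k)$, all diagonal entries of $e$ are equal. Hence $\tau(E_G)\subseteq\Zl$. The Steinberg character of $G^*(k)$ satisfies $\St(x)=\pm|C(x)|_p$, so (\ref{equation degree}) gives
\[
\tau(e)=\sum_x\frac{e(x)\St(x)^2}{|C(x)|}.
\]
The form $(a,b)\mapsto\sum_x a(x)b(x^{-1})/|C(x)|$ is perfect on $\mathsf{K}$. Indeed its matrix in the basis of irreducible Brauer characters is the inverse of the Cartan matrix, whose determinant is a power of $p$ (\cite[Sections 16 and 18]{Ser}). The ring $\mathsf{K}$ is stable under $x\mapsto x^{-1}$. The element $\St$ is a unit of $\mathsf{K}$, because it is annihilated by a polynomial whose roots are units of $\Zl$. Thus $(a,b)\mapsto\tau(ab)$ is also perfect on $\mathsf{K}$.

Finally, if $e\in E_G$ then $\tau(e\mathsf{K})\subseteq\tau(E_G)\subseteq\Zl$, and so $e\in\mathsf{K}$.
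\end{proof}

\begin{lemma}\label{lemma injective}
Every semisimple tame parameter over $\Ql$ is $\phi_\pi$ for some $\pi\in\Pi_G$. In particular $\Psi_G$ is injective.
\end{lemma}
\begin{proof}
Let $(s,\varphi)$ be such a parameter, and let $S$ be a maximal torus of its centralizer in $\hG$. The centralizer of $S$ in ${}^LG$ is conjugate to ${}^LM$ for a standard Levi subgroup $M$ (\cite[Lemma 3.5]{Bor}). By (\ref{equation Frobenius}) and Theorem \ref{theorem FS}(iii) we may assume that $M=G$, so that $S=(Z(\hG)^\theta)^\circ$.

The centralizer $C$ of $s$ in $\hG$ is connected and reductive, and $\varphi$ acts on it by a semisimple automorphism. If the derived group of $C$ were nontrivial, its $\varphi$-fixed points would form a reductive group of positive dimension (\cite[8.1, 10.12]{St}). It would contain a torus which is not central in $\hG$, and this is impossible. So $C$ is a torus, on which $\varphi$ acts with finite order, and $(C^\varphi)^\circ=S$.

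Let $x$ be such that $s$ lies in $\widehat x$, and let $\pi\in\Pi_G$ be an irreducible quotient of $\ind_K^G\chi_x$. By Lemma \ref{lemma inertia} we may write $\phi_\pi=(s,c\varphi)$, and necessarily $c\in C$. Since $C=S\cdot\{t\,\varphi t^{-1}\varphi^{-1},\ t\in C\}$, we can conjugate by $C$ to get $c\in S$. A suitable unramified twist of $\pi$ then has parameter $(s,\varphi)$.
\end{proof}

\section{Functions with prescribed leading term}\label{section Lefschetz}

This section concerns only the dual group. Fix $\lambda\in X^+$. Let $\widehat Q$ be the parabolic subgroup of $\hG$ \emph{opposite} to the standard one with Levi subgroup $\hM_\lambda$, and put $\Y=\hG/\widehat Q$, with base point $y_0$. The group ${}^LG$ acts on $\Y$, and the stabilizer of $y_0$ is $\widehat Q\rtimes\langle\theta\rangle$. Let $\Lb$ be the equivariant line bundle such that this stabilizer acts on $\Lb_{y_0}$ by $\lambda$. The scheme
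\[
\mathcal{I}=\{(g,y)\in\hG\times\Y,\ gy=y\}\simeq\hG\times^{\widehat Q}\widehat Q
\]
is smooth over $\mathbb{Z}_\ell$, so $\mathcal{O}_{\mathcal{I}}$ is a perfect complex on $\hG\times\Y$. An element $b\in\mathbb{Z}_\ell[\hM_\lambda]^{\hM_\lambda}$ defines a function on $\mathcal{I}$: the value $b(g,hy_0)$ is the value of $b$ at the projection of $h^{-1}gh$ to $\hM_\lambda$.

Let $\mathcal{A}$ be the derived pullback of $\mathcal{O}_{\mathcal{I}}$ to $\Par_G\times\Y$ along $(s,\varphi,y)\mapsto(s,y)$. Let $a$ be the automorphism $(s,\varphi,y)\mapsto(s,\varphi,\varphi^{-1}y)$ of $\Par_G\times\Y$. Since $\mathcal{I}$ is stable under ${}^LG$ and $\varphi s\varphi^{-1}=s^q$, the complex $a^*\mathcal{A}$ is the derived pullback of $\mathcal{O}_{\mathcal{I}}$ along $(s,\varphi,y)\mapsto(s^q,y)$. The map $(g,y)\maps to(g^q,y)$ sends $\mathcal{I}$ into itself, so we obtain a morphism $a^*\mathcal{A}\to\mathcal{A}$. We tensor it with the action $a^*\Lb\to\Lb$ of $\varphi$, and compose with multiplication by $b$. This gives an endomorphism of
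\[
R\Gamma(\Par_G\times\Y,\mathcal{A}\otimes\Lb),
\]
which is a perfect complex of $\mathcal{O}(\Par_G)$-modules because $\Y$ is smooth and projective. We define $R_{\lambda,b}\in\mathcal{O}(\Par_G)$ to be its trace.

The construction commutes with base change, and it gives the same value at conjugate $\Ql$-points. As $\Par_G$ is flat and reduced, $R_{\lambda,b}$ is $\hG$-invariant. By linearity we get $R_{\lambda,b}\in\R_G$ for all $b\in\Cl_{M_\lambda}$.

We now work over $\Ql$. We call a semisimple point $(s,\varphi)$ \emph{regular} if the identity component of its centralizer in $\hG$ is a torus.

\begin{lemma}\label{lemma Lefschetz}
Let $(s,\varphi)$ be regular, with connected centralizer $S$. The set $\Y^{s,\varphi}$ of common fixed points is finite and is fixed pointwise by $S$. Moreover
\begin{equation}\label{equation Lefschetz}
R_{\lambda,b}(s,\varphi)=\sum_{y\in\Y^{s,\varphi}}b(s,y)\,(\varphi\,|\,\Lb_y)\,
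\frac{\det(1-q\varphi^{-1}\,|\,T_y\Y^s)}{\det(1-\varphi^{-1}\,|\,T_y\Y^s)},
\end{equation}
where $(\varphi\,|\,\Lb_y)$ is the scalar by which $\varphi$ acts on $\Lb_y$, and the denominators are nonzero.
\end{lemma}
\begin{proof}
The group generated by $s$ and $\varphi$ has reductive closure. So $\Y^s$ and $\Y^{s,\varphi}$ are smooth and projective, and $T_y\Y^{s,\varphi}$ is the image of $\g^{s,\varphi}=\Lie S$. The $S$-orbits in $\Y^{s,\varphi}$ are therefore open, hence closed. Being complete and affine, they are points. Thus $\varphi$ has finitely many fixed points on $\Y^s$, and does not have the eigenvalue $1$ on their tangent spaces.

The restriction of $\mathcal{A}$ to the fiber over $(s,\varphi)$ has cohomology sheaves
\[
\mathcal{T}_j=\mathcal{T}or_j^{\hG\times\Y}(\mathcal{O}_{\mathcal{I}},\mathcal{O}_{\{s\}\times\Y}).
\]
Our morphism $a^*\mathcal{A}\to\mathcal{A}$ acts on them through the map
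\[
f(g,y)=(\varphi^{-1}g^q\varphi,\varphi^{-1}y),
\]
which preserves both $\mathcal{I}$ and $\{s\}\times\Y$. These two smooth subvarieties meet along the smooth scheme $\Y^s$. Hence $\mathcal{T}_j=\bigwedge^j\mathcal{N}^*$, functorially in $f$, where $\mathcal{N}$ is the quotient of the tangent bundle of $\hG\times\Y$ along $\Y^s$ by the sum of their tangent bundles.

Let $\mathfrak{q}_y$ be the Lie algebra of the stabilizer of $y$. Projecting to $T_s\hG\simeq\g$, we find
\[
\mathcal{N}_y=\g/\big(\mathfrak{q}_y+(1-\Ad s)\g\big)=\g^s/(\g^s\cap\mathfrak{q}_y)=T_y\Y^s .
\]
On $\g^s$, the differential at $s$ of $g\mapsto\varphi^{-1}g^q\varphi$ is $q\Ad\varphi^{-1}$. So at a point $y$ of $\Y^{s,\varphi}$, the alternating sum of the traces of $f$ on the fibers of the $\mathcal{T}_j$ is $\det(1-q\varphi^{-1}\,|\,T_y\Y^s)$.

By the hypercohomology spectral sequence, $R_{\lambda,b}(s,\varphi)$ is the alternating sum of the traces on the spaces $H^i(\Y^s,\mathcal{T}_j\otimes\Lb)$. The fixed point formula of Atiyah and Bott (\cite[Theorem 4.12]{AB}), applied to the automorphism $\varphi^{-1}$ of $\Y^s$, now gives (\ref{equation Lefschetz}).
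\end{proof}

The next result is the counterpart of Proposition \ref{proposition leading term}.

\begin{prop}\label{proposition spectral leading term}
Let $\lambda,\mu\in X^+$ and $b\in\Cl_{M_\lambda}$. Then $\res_{M_\mu}(R_{\lambda,b})$ has $\mu$-degree at most $(\lambda,\mu)$. For $\mu=\lambda$, its component of degree $(\lambda,\lambda)$ is $\lambda(\varphi)b(s)$.
\end{prop}
\begin{proof}
Put $M=M_\mu$ and $\eta=\eta_\mu$. We must prove the corresponding assertions on the Laurent polynomial $z\mapsto R_{\lambda,b}(s,\eta(z)\varphi)$, for every semisimple point $(s,\varphi)$ of $\Par_M$.

Let $S$ be a maximal torus of the centralizer of $(s,\varphi)$ in $\hG$ containing the image of $\eta$. Then $S\subseteq\hM$. Decomposing $\g^s$ into weight spaces for $S$, we see that $\g^{s,t\varphi}=\Lie S$ for $t$ in a dense open subset of $S$. By density we may therefore assume that $(s,\varphi)$ is regular, with connected centralizer $S$. The same then holds for $(s,\eta(z)\varphi)$ for all but finitely many $z$. By Lemma \ref{lemma Lefschetz}, these points all have the same fixed points in $\Y$.

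For $y\in\Y^{s,\varphi}$, let $d_y$ be the weight of $\eta$ on $\Lb_y$. Diagonalize $\varphi^{-1}$ and $\eta$ simultaneously on $T_y\Y^s$, with eigenvalues $\beta_{y,i}\neq 1$ and weights $n_{y,i}$. Formula (\ref{equation Lefschetz}) becomes
\[
R_{\lambda,b}(s,\eta(z)\varphi)=\sum_{y}b(s,y)\,(\varphi\,|\,\Lb_y)\,z^{d_y}\prod_i\frac{1-q\beta_{y,i}z^{-n_{y,i}}}{1-\beta_{y,i}z^{-n_{y,i}}} .
\]
Each factor of the product is a rational function of $z$ with no pole at infinity. The connected components of the fixed locus of $\eta$ in $\Y$ are the orbits $\hM wy_0$ with $w\in W$, and on such a component $\eta$ acts on $\Lb$ with weight $(w\lambda,\mu)$. By (\ref{equation convexity}) we get $d_y\leq(\lambda,\mu)$, which proves the first assertion.

If $\mu=\lambda$, then $d_y=(\lambda,\lambda)$ forces $w\lambda=\lambda$, hence $y=y_0$. This point is indeed fixed by $s$ and $\varphi$. By our choice of $\widehat Q$, all weights of $\eta$ on $T_{y_0}\Y$ are positive, so the product attached to $y_0$ equals $1$ at infinity. The coefficient of $z^{(\lambda,\lambda)}$ is therefore $b(s)\lambda(\varphi)$.
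\end{proof}

\section{The isomorphism}

\subsection{Groups with connected center}

\begin{thm}\label{theorem connected}
If $G$ has connected center, then $\Psi_G:\R_G\to\E_G$ is an isomorphism. Moreover, for each $\lambda\in X^+$ choose elements $b\in\Cl_{M_\lambda}$ whose images form a basis of $E_{M_\lambda}$. Then the functions $R_{\lambda,b}$ form a $\Zl$-basis of $\R_G$.
\end{thm}
\begin{proof}
Take $\lambda\in X^+$ and $b\in\Cl_{M_\lambda}$. Write $\Psi_G(R_{\lambda,b})=\sum_\nu e_\nu$ with $e_\nu\in\E_G^\nu$. We claim that
\begin{equation}\label{equation triangular}
\sym(e_\lambda)=\Psi_{M_\lambda}(b),\qquad e_\nu=0\ \text{ if }\ \nu\neq\lambda\ \text{ and }\ \|\nu\|\geq\|\lambda\| .
\end{equation}
Let $\mu$ be any element of maximal norm in the finite set $\{\lambda\}\cup\{\nu,\ e_\nu\neq0\}$. Every other element $\nu$ of this set satisfies $(\nu,\mu)<(\mu,\mu)$. By Lemma \ref{lemma compatibility},
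\[
\sum_\nu c_{M_\mu}(e_\nu)=\Psi_{M_\mu}\big(\res_{M_\mu}(R_{\lambda,b})\big).
\]
We compare the components of $\mu$-degree $(\mu,\mu)$. On the left we get $\varpi^\mu\sym(e_\mu)$, by Proposition \ref{proposition leading term}. On the right, Proposition \ref{proposition spectral leading term} and Lemma \ref{lemma compatibility} give $0$ if $\mu\neq\lambda$, and $\varpi^\lambda\Psi_{M_\lambda}(b)$ if $\mu=\lambda$. The case $\mu\neq\lambda$ is impossible, since then $e_\mu\neq0$ and $\sym$ is injective. This proves (\ref{equation triangular}).

By Proposition \ref{proposition inertial} applied to $M_\lambda$, we can choose the elements $b$ as in the statement. By Proposition \ref{proposition leading term}, the corresponding $e_\lambda$ form a basis of $\E_G^\lambda$. Only finitely many $\lambda$ have norm below a given bound. So (\ref{equation triangular}) and induction on $\|\lambda\|$ show that the $\Psi_G(R_{\lambda,b})$ form a basis of $\E_G$. As $\Psi_G$ is injective by Lemma \ref{lemma injective}, both assertions follow.
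\end{proof}

\subsection{The general case}\label{section general}

Let $G$ be any unramified group. Let $D$ be the image torus of $T$ in the adjoint group, and put $\tG=G\rtimes D$. This is an unramified group whose center is isomorphic to $T$, so Theorem \ref{theorem connected} applies to it. Put $D_1=\ker(D(O)\to D(k))$ and $\Delta=D(F)/D_1$. We compare the rings attached to $G$ and to $\tG$.

The ring $\E_{\tG}$ is the Hecke algebra of $(J\rtimes D_1,\psi_J)$, and it is graded by $\Delta$ according to supports. Its degree zero part consists of the elements of $\E_G$ which are invariant under conjugation by $D_1$. Now $D_1$ normalizes $(J,\psi_J)$, and every double coset of $J$ has a representative $n$ normalizing $T$. For $d\in D_1$ we have $dnd^{-1}\in n(T\cap K_1)$, and $\psi_J$ is trivial on $T\cap K_1$. Hence $D_1$ acts trivially on $\E_G$, and $\E_G$ is the degree zero part of $\E_{\tG}$. Equivalently,
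\begin{equation}\label{equation E descent}
\E_G=\{e\in\E_{\tG},\ e(\widetilde\pi\chi)=e(\widetilde\pi)\ \text{ for all }\widetilde\pi\in\Pi_{\tG}\text{ and }\chi:\Delta\to\Ql^\times\}.
\end{equation}

Dually, $\widehat{\tG}$ is a central extension of $\hG$ by the torus $\widehat D$. The flat group scheme $\Par_D$ acts on $\Par_{\tG}$ by multiplication, and the projection $\mathrm{pr}:\Par_{\tG}\to\Par_G$ is a $\Par_D$-torsor for the flat topology. Indeed, $s$ and $\varphi$ lift locally, and the lifts satisfy $\varphi s\varphi^{-1}=s^q$ up to an element of $\widehat D$. This defect can be removed locally by changing the lift of $s$, because $t\mapsto\theta(t)t^{-q}$ is an isogeny of $\widehat D$. Two lifts satisfying the relation differ by a unique point of $\Par_D$. Since $\Par_D$ is also reduced, we get
\begin{equation}\label{equation R descent}
\R_G=\{f\in\R_{\tG},\ f\text{ is invariant under }\Par_D(\Ql)\}.
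\end{equation}
The conjugacy classes in $\Par_D(\Ql)$ correspond to the characters of $\Delta$. So by Theorem \ref{theorem FS}(ii), the isomorphism $\Psi_{\tG}$ maps the subring (\ref{equation R descent}) onto the subring (\ref{equation E descent}).

It remains to see that $\Psi_{\tG}$ restricts to $\Psi_G$. The restriction of $\widetilde\pi\in\Pi_{\tG}$ to $G$ is semisimple of finite length (\cite{Hen}). It has a constituent $\pi\in\Pi_G$ containing the $(J\rtimes D_1,\psi_J)$-eigenline of $\widetilde\pi$ after projection, so that $e(\widetilde\pi)=e(\pi)$ for $e\in\E_G\otimes\Ql$. For $f\in\R_G$, Theorem \ref{theorem FS}(iv) gives
\[
\Psi_G(f)(\widetilde\pi)=f(\phi_\pi)=f(\mathrm{pr}(\phi_{\widetilde\pi}))=\Psi_{\tG}(f\circ\mathrm{pr})(\widetilde\pi).
\]
Thus $\Psi_G(f)=\Psi_{\tG}(f\circ\mathrm{pr})$. In particular $\Psi_G(1)=1$, which means that every $\pi\in\Pi_G$ has a tame parameter. Together with Proposition \ref{proposition depth zero}, this proves our main result.

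\begin{thm}\label{theorem main}
Let $G$ be an unramified reductive group over $F$ and let $\ell\neq p$. The morphism of Fargues and Scholze induces an isomorphism of $\Zl$-algebras
\[
\Psi_G:\ \mathcal{O}(\Par_G)^{\hG}\otimes_{\mathbb{Z}_\ell}\Zl\ \xrightarrow{\ \sim\ }\ \End_G\big(\Wh(G,\psi)_0\big),
\]
where $\Wh(G,\psi)_0$ is the depth zero summand of the Gelfand--Graev representation over $\Zl$.
\end{thm}

\begin{rem}
Every non-degenerate character of $U$ is conjugate under $D(F)$ to one normalized like $\psi$. Conjugation by $D(F)$ does not change parameters, by Theorem \ref{theorem FS}(iv) applied to $\tG$. So the theorem holds for all Whittaker data.
\end{rem}

\section{Applications}\label{section applications}

We begin with the Bernstein center. The next result completes the depth zero part of the conjecture of \cite{DHKMb}, and gives an integral form of the surjectivity in \cite[4.3]{BH}.

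\begin{corollary}\label{corollary center}
The morphism of Fargues and Scholze sends $\R_G$ into $\Z_G$. Hence the natural map $\Z_G\to\E_G$ is surjective and has a multiplicative section.
\end{corollary}
\begin{proof}
Take $f\in\R_G$, extended by zero to all parameters, and let $z$ be its image in the Bernstein center of $G$ over $\Ql$. The pullback of $f$ to the parameters of $\tG$ gives an element $\widetilde z\in\Z_{\tG}$, by Theorem \ref{theorem FS}(i). By Theorem \ref{theorem FS}(iv), $z$ and $\widetilde z$ act by the same scalar on each irreducible $\Ql$-representation of $\tG$. These representations separate the elements of $C_c^\infty(\tG,\Ql)$, so $z$ and $\widetilde z$ act in the same way on this space. Therefore $z$ preserves $C_c^\infty(\tG,\Zl)$. Restriction of functions maps this module $G$-equivariantly onto $C_c^\infty(G,\Zl)$, so $z\in\Z_G$. The second assertion follows from Theorem \ref{theorem main}.
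\end{proof}

Let $V$ be a representation of depth zero over a $\Zl$-algebra. Proposition \ref{proposition depth zero}, applied to $\psi^{-1}$, gives
\begin{equation}\label{equation Whittaker}
V_{U,\psi}\simeq\big(V\otimes\Wh(G,\psi^{-1})\big)_G\simeq\big(V\otimes\ind_J^G\psi_J^{-1}\big)_G\simeq\Hom_G(V_G,V).
\end{equation}
As usual, $V$ is called $\psi$-generic if this module is nonzero. An irreducible $\Fl$-representation is called supercuspidal if it is not a subquotient of a representation parabolically induced from an irreducible representation of a proper Levi subgroup.

\begin{corollary}\label{corollary mod l}
The map $\pi\mapsto\phi_\pi$ is a bijection from the set of irreducible $\psi$-generic $\Fl$-representations of $G$ of depth zero to the set of conjugacy classes of semisimple tame parameters over $\Fl$. Such a $\pi$ is supercuspidal if and only if no conjugate of $\phi_\pi$ factors through ${}^LM$ for a proper standard Levi subgroup $M$.
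\end{corollary}
\begin{proof}
By (\ref{equation Whittaker}), these representations are the irreducible quotients of the finitely generated projective module $V_G\otimes\Fl$. They correspond to the simple modules over $\E_G\otimes\Fl\simeq\R_G\otimes\Fl$, that is, to the semisimple tame parameters. The excursion operators are defined over $\Zl$ and act on $V_G$ through $\Psi_G$, so this bijection is $\pi\mapsto\phi_\pi$.

If $\pi$ is not supercuspidal, then $\phi_\pi$ factors through a proper Levi subgroup by Theorem \ref{theorem FS}(iii). Conversely, suppose that $\phi_\pi$ factors through ${}^LM$ with $M\neq G$. It is semisimple as a parameter of $M$, so it is $\phi_\sigma$ for an irreducible quotient $\sigma$ of $V_M\otimes\Fl$. Equality (\ref{equation Frobenius}) also holds over $\Fl$. Hence $i_{P^-}\sigma$ has an irreducible $\psi$-generic subquotient of depth zero. Its parameter is $\phi_\pi$, so it is $\pi$.
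\end{proof}

Finally, every family of tame parameters gives rise to a family of representations.

\begin{corollary}
Let $\Lambda$ be a commutative $\Zl$-algebra and let $\rho\in\Par_G(\Lambda)$. View $\Lambda$ as an $\E_G$-algebra through $\Psi_G^{-1}$ and evaluation at $\rho$, and put $V_\rho=V_G\otimes_{\E_G}\Lambda$. Then $(V_\rho)_{U,\psi}$ is free of rank one over $\Lambda$, and the element of $\Z_G$ attached to $f\in\R_G$ acts on $V_\rho$ by $f(\rho)$.
\end{corollary}
\begin{proof}
Since $V_G$ is finitely generated and projective, (\ref{equation Whittaker}) gives $(V_\rho)_{U,\psi}\simeq\E_G\otimes_{\E_G}\Lambda=\Lambda$. The element of $\Z_G$ attached to $f$ by Corollary \ref{corollary center} acts on $V_G$ by $\Psi_G(f)$, hence on $V_\rho$ by $f(\rho)$.
\end{proof}

\end{document}
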